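\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{hyp}{Hypothesis Z}

\def\eps{\varepsilon}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\OO{\mathcal{O}}
\newcommand{\mf}{\mathfrak}
\newcommand{\saw}[1]{\left(\!\left(#1\right)\!\right)}

\title{Searching for primitive roots in every finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
\noindent
We give a deterministic algorithm that, for any finite field $\F_q$, produces in time $(\log q)^{O(1)}$ a list of elements almost all of which are primitive roots. The exponent is independent of the characteristic and the degree. The analytic input is a fixed zero-free half-plane for Hecke $L$-functions, which follows from the generalized Riemann hypothesis (GRH) and is the main theorem of two recent preprints. Even under GRH, such a list was previously available only for bounded degree or small characteristic. Our elements are built from Brumer--Stark units attached to real quadratic fields.
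\end{abstract}

\section{Introduction}\label{intro}

A primitive root of the finite field $\F_q$, where $q=p^n$, is a generator of $\F_q^*$. When $n=1$ one can look for one among $2,3,4,\dots$, and the length of this search is the least primitive root $g(p)$. Burgess \cite{Burgess} proved that $g(p)\ll p^{1/4+\eps}$. McGown and Trudgian \cite{MT} gave an explicit bound of this strength, and their range for Grosswald's conjecture was recently extended by Bagger \cite{Bagger}. Under GRH, Wang \cite{Wang} showed that $g(p)\leq(\log p)^{O(1)}$, and Shoup \cite{Shoup} obtained the exponent $6$; see also \cite{Bach}. A bound of Wang's shape needs only a zero-free half-plane for Dirichlet $L$-functions, such as the one in \cite{QRH}.

For general $n$, the corresponding question is the \emph{search problem} studied in \cite{Shoup}: construct, deterministically and in time polynomial in $\log q$, a subset of $\F_q$ that contains a primitive root. Table~\ref{tab} lists what is known. It leaves the problem open, even under GRH, as soon as $n$ is unbounded and $p$ exceeds every power of $n$. For instance, when $n$ is about $\log p$, all the bounds in the table are exponential in $\sqrt{\log q}$ or worse.

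\begin{table}[ht]
\centering
\caption{Earlier constructions of search sets and generating sets for $\F_{p^n}^*$}\label{tab}\medskip
\begin{tabular}{l|c|c|c}
Source & Degree & Time & Hypothesis\\
\hline
Shoup \cite{Shoup}, Shparlinski \cite{Shp90} & any & $(np)^{O(1)}$ & none\\
Wang \cite{Wang}, Shoup \cite{Shoup} & $n\leq2$ & $(\log p)^{O(1)}$ & GRH\\
Buchmann and Shoup \cite{BS} & any & $(n\log p)^{O(n)}$ & GRH
\end{tabular}
\end{table}

We solve the search problem for all finite fields, using the following statement.

\begin{hyp}
There is a constant $\vartheta\in[\frac12,1)$ such that no Hecke $L$-function of a finite-order character of a number field has a zero with real part greater than $\vartheta$.
\end{hyp}

GRH is the case $\vartheta=1/2$. Building on \cite{QRH}, Cureton and Thorner \cite{CT} have obtained Hypothesis~Z with $\vartheta=31/32$, and Liu \cite{Liu} with $\vartheta=7/8$. Granting either preprint, everything below is unconditional. We keep the hypothesis in our statements because those papers are so recent. A finite field is always given by $p$ and an irreducible polynomial over $\F_p$.

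\begin{theorem}\label{T:search}
Assume Hypothesis~Z. There is a deterministic algorithm that, given a finite field $\F_q$ and an integer $E\geq1$, outputs in time $(E\log 2q)^{O(1)}$ a non-empty list of elements of $\F_q$ in which the proportion of primitive roots is greater than $1-1/E$.
\end{theorem}

This follows by a short argument from the next result, which replaces the exponent $O(n)$ of Buchmann and Shoup by a constant.

\begin{theorem}\label{T:gen}
Assume Hypothesis~Z. A set of generators of $\F_q^*$ can be computed deterministically in time $(\log 2q)^{O(1)}$.
\end{theorem}

Both are consequences of our main theorem (Theorem~\ref{T:main}). It exhibits one family of polynomials over $\Q$, independent of $p$ and $n$, whose first $(\log q)^{O(1)}$ members play the role in $\F_q$ that small integers play in $\F_p$.

The only known way to recognize a primitive root is to use the prime factors of $q-1$. We show that these are all that is needed to find one.

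\begin{cor}\label{C:factor}
Assume Hypothesis~Z. Given $\F_q$ and the prime factors of $q-1$, one can find a primitive root, and a primitive polynomial of degree $n$ over $\F_p$, in deterministic polynomial time.
\end{cor}

We also obtain the non-residue theorem of \cite{BS} without its restriction to fixed $n$. The integer $k$ may be as large as $q-1$.

\begin{cor}\label{C:nonres}
Assume Hypothesis~Z. Given $\F_q$ and a divisor $k>1$ of $q-1$, one can find an element of $\F_q^*$ that is not a $k$-th power in deterministic time $(\log q)^{O(1)}$.
\end{cor}

Kopparty, Kumar and Saks \cite{KKS} asked how much advice a polynomial-time algorithm needs in order to output a primitive root. Shparlinski \cite{Shp18} showed unconditionally that $(\frac12+o(1))\log_2p+O(\log n)$ bits suffice.

\begin{cor}\label{C:advice}
Assume Hypothesis~Z. Then $O(\log\log 4q)$ bits of advice suffice.
\end{cor}

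The exponents in these results are large and we have not computed them. We do not improve the bounds for $g(p)$ itself.

The difficulty is that a number field with residue field $\F_q$ has degree at least $n$, and computing generators for products of its small prime ideals appears to be hard. We use elements that are given by a formula instead. The model is Weil's theorem \cite{Weil} that Jacobi sums define Hecke characters; Hayes \cite{Hayes} considered Brumer--Stark units from the same point of view. Let $r$ be a large prime factor of $q-1$. Reducing such elements modulo $p$ gives a ray class character, which detects $r$-th power non-residues provided that a certain value $L(0,\eta)$ is non-zero modulo $r$. Here $\eta$ must have small conductor and a prescribed value at $p$.

We do not know how to find such an $\eta$ over $\Q$. The new step is to find one over a field $\Q(\sqrt{t^2-4})$ in which $p$ is inert. The value at $p$ is then determined by a fixed Dirichlet character, while $t$ remains free. The relevant zeta values are Dedekind sums plus a linear function of $t$, a feature exploited by Bir\'o \cite{Biro}. We combine the large sieve with an additive relation among these sums to show that they do not all vanish. Stevens \cite{Stevens} used relations of this kind to prove non-vanishing without a condition at $p$ or a bound on the conductor.

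We put $L=2+\lfloor\log_2q\rfloor$. A quantity is \emph{small} if it is at most $L^c$, where $c$ depends only on $\vartheta$. Implied constants depend at most on $\vartheta$. We write $N$ for the absolute norm and $d_K$ for the discriminant of a number field $K$. Hypothesis~Z is assumed from now on.

The ingredients are assembled in \S\ref{prep}. The main theorem is proved in \S\ref{main}, and \S\ref{cons} derives the results above from it.

\section{Preparations}\label{prep}

We need a prime ideal theorem, a supply of traces $t$ for which $p$ is inert, a non-vanishing result for Dedekind sums, and a way to compute Brumer--Stark units.

\subsection{A prime ideal estimate}

Fix a smooth function $W\geq0$ supported on $[1,2]$ with integral $1$.

\begin{lemma}\label{pnt}
Let $K$ be a number field of degree $d$, let $\psi$ be a narrow ray class character modulo $\mf c$, and let $x\geq2$. For real $\tau$ put
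\[
 \Sigma(\psi,\tau)=\sum_{\mf p}\psi(\mf p)\,N\mf p^{-i\tau}\,W(N\mf p/x)\log N\mf p,
 \qquad \mathcal L=d\log\bigl(|d_K|\,N\mf c\,(|\tau|+2)\bigr),
\]
where $\mf p$ runs over the primes of degree one not dividing $d_KN\mf c$. If $\psi$ is non-principal, then $\Sigma(\psi,\tau)\ll x^\vartheta\mathcal L$. If $\psi$ is principal, then $\Sigma(\psi,0)=x+O(x^\vartheta\mathcal L)$.
\end{lemma}

\begin{proof}
Use the smoothed explicit formula for the primitive character inducing $\psi$ (see \cite[Chapter 5]{IK}). The number of non-trivial zeros with ordinate in $[T,T+1]$ is $O(d\log(|d_K|N\mf c(|T|+2)))$, and the Mellin transform of $W$ decays rapidly. So the zeros and the gamma factors contribute $O(x^\vartheta\mathcal L)$. Removing prime powers and primes of higher degree costs $O(d\sqrt x)$. Removing the divisors of $d_KN\mf c$ costs $O(\mathcal L)$.
\end{proof}

\begin{lemma}\label{kummer}
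There is a constant $c$ such that the following hold for $k\geq2$.
\begin{enumerate}
\item If $x\geq k^c$, each reduced class modulo $k$ contains $\gg x/(k\log x)$ primes in $[x,2x]$.
\item Let $p\nmid2k$, $k'\mid k$ and $x\geq(k\log p)^c$. There are $\gg x/(k^2\log x)$ primes $m\neq p$ in $[x,2x]$ such that $m\equiv1\pmod{2k}$ and $p$ has order $k'$ in $\F_m^*/(\F_m^*)^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part follows from Lemma~\ref{pnt} by orthogonality. For the second, take $K=\Q(\zeta_{2k})$ and let $\psi(\mf p)$ be the $k$-th power residue symbol of $p$. The polynomial $X^k-p$ is Eisenstein at the primes above $p$, so $\psi$ has order $k$. Its conductor divides $(kp)^k$. Apply orthogonality to select the primes $\mf p$ at which $\psi$ equals a given root of unity of order $k'$. At most $2k$ of them lie above each $m$.
\end{proof}

\subsection{A collection of traces}

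Call an integer $t\geq3$ \emph{good} if $t^2-4$ is a quadratic non-residue modulo $p$. We first show that there are many good integers. The device of factoring out a prime is familiar from work on sign changes of multiplicative functions, for example \cite{MR}.

\begin{lemma}\label{good}
There is a small integer $P$ such that, for each positive integer $Y$ with $16PY<p$, at least $Y/6$ integers $t\leq16PY$ are good.
\end{lemma}

\begin{proof}
Let $\lambda$ be the Legendre symbol modulo $p$. Give the primes $\ell\in[P,2P]$ weights $w_\ell$ proportional to $W(\ell/P)\log\ell$, with sum $1$. By Lemma~\ref{pnt} we may choose a small $P$ so that
\begin{equation}\label{twist}
 \Bigl|\sum_\ell w_\ell\lambda(\ell)\ell^{-i\tau}\Bigr|\leq\frac1{10}\qquad(|\tau|\leq p^3).
\end{equation}
Let $F_1$ and $F_2$ be the restrictions of $y\mapsto\lambda(\lfloor y\rfloor)$ to $[Y,2Y)$ and $[PY,4PY)$, extended by zero. Put $\widehat F_j(\tau)=\int F_j(y)y^{i\tau}\,dy/y$. Then
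\[
 I_\ell:=\lambda(\ell)\int F_1(y)F_2(\ell y)\frac{dy}y
 =\frac{\lambda(\ell)}{2\pi}\int\overline{\widehat F_1(\tau)}\,\widehat F_2(\tau)\,\ell^{-i\tau}\,d\tau .
\]
Each $F_j$ has total variation at most $p$, so $|\widehat F_j(\tau)|\leq p/|\tau|$. By (\ref{twist}), Cauchy's inequality and Plancherel's theorem,
\[
 \sum_\ell w_\ell I_\ell\leq\frac1{10}\sqrt{\log2\cdot\log4}+\frac1{\pi p}<\frac12\log2 .
\]
Choose $\ell$ with $I_\ell<\frac12\log2$. The set of $y\in[Y,2Y)$ with $\lambda(\lfloor\ell y\rfloor)\neq\lambda(\ell\lfloor y\rfloor)$ has $dy/y$-measure at least $\frac14\log2>\frac16$. Hence $\lambda$ is non-constant on $[\ell k,\ell k+\ell)$ for at least $Y/6$ integers $k\in[Y,2Y)$. Each of these disjoint intervals contains an $x$ with $\lambda(x(x+1))=-1$. Take $t=4x+2$, for which $t^2-4=16x(x+1)$.
\end{proof}

Given $\mathcal A\subset[1,X]\cap\Z$ and a prime $\ell$, call a class modulo $\ell$ \emph{deficient} if it contains fewer than $|\mathcal A|/(2\ell)$ elements of $\mathcal A$.

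\begin{lemma}\label{sieve}
If $|\mathcal A|\geq\delta X$ and $4z^2\leq X$, the total number of deficient classes to prime moduli in $[z,2z]$ is at most $16z/\delta$.
\end{lemma}

\begin{proof}
Let $\mathcal A(\ell,h)$ count the elements congruent to $h$ modulo $\ell$. The large sieve \cite[Chapter 7]{IK} gives
\[
 \sum_{\ell\leq2z}\ell\sum_{h\bmod\ell}\bigl(\mathcal A(\ell,h)-|\mathcal A|/\ell\bigr)^2\leq(X+4z^2)|\mathcal A|\leq2X|\mathcal A|.
\]
Each deficient class contributes at least $|\mathcal A|^2/(8z)$.
\end{proof}

\begin{prop}\label{traces}
Suppose $p$ exceeds a sufficiently large power of $L$. There are a small prime $m\equiv1\pmod{4n}$ and a $2n$-th power $a_0\in\F_m^*$ with $a_0^2\neq1$ such that the following hold.
\begin{enumerate}
\item The order of $p$ in $\F_m^*/(\F_m^*)^{2n}$ is $n$.
\item Let $1\leq a<m$ and $v^\pm=(a,\pm m)$. There is a primitive vector $w\in\Z^2$ with small coordinates such that $w\equiv a_0v^\pm\pmod m$ and $\det(v^\pm,w)>0$. Moreover, for each sign, at least two small good integers occur as traces of matrices $\gamma\in SL_2(\Z)$ with $\gamma v^\pm=w$.
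\end{enumerate}
\end{prop}

\begin{proof}
Let $M$ be a sufficiently large fixed power of $L$, and let $C$ be a sufficiently large fixed power of $2M$. Put $X=16PC^2$, which is small and so less than $p$. By Lemma~\ref{good}, the set $\mathcal T$ of good integers up to $X$ has at least $\delta X$ elements, where $\delta=1/(96P)$.

By Lemma~\ref{kummer}, there are $\gg M/(n^2\log M)$ primes $m\in[M,2M]$ with $m\equiv1\pmod{4n}$ that satisfy the first assertion. For each of them, the admissible values of $a_0$ give $\gg M/n$ classes $a_0+a_0^{-1}$. The total exceeds $16M/\delta$, so by Lemma~\ref{sieve} one of these classes is not deficient for $\mathcal T$. Fix this $m$ and $a_0$, and put
\[
 \mathcal T'=\{t\in\mathcal T: t\equiv a_0+a_0^{-1}\!\!\pmod m\}.
\]
Then $|\mathcal T'|\geq\delta'X$, where $\delta'=\delta/(4M)$.

Now fix $a$. Consider pairs of primes $\ell_+,\ell_-\in(C,2C)$ with
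\[
 \ell_\pm\equiv\pm1\pmod{2a},\qquad\ell_\pm\equiv\mp a_0a\pmod m .
\]
There are $\gg C^2/(M^2\log C)^2$ such pairs. For each, set
\[
 x=\frac{\ell_--\ell_+}2,\qquad y=\frac{\ell_++\ell_-}{2a},\qquad w=(x,my).
\]
Then $w\equiv a_0v^\pm\pmod m$ and $\det(v^\pm,w)=m(ay\mp x)=m\ell_\pm$. The vector $w$ is primitive, because $\ell_+\neq\ell_-$ and $m\nmid x$.

Fix a sign. Complete $v=v^\pm$ to a basis $v,v^*$ of determinant $1$, and write $w=a'v+cv^*$. Then $c=m\ell_\pm$ and $(a',c)=1$. If $t\equiv a'+a'^{-1}\pmod c$, the matrix
\[
 \begin{pmatrix}a'&(a'(t-a')-1)/c\\c&t-a'\end{pmatrix}
\]
in this basis has determinant $1$ and trace $t$, and takes $v$ to $w$. From $w\equiv a'v\pmod c$ we get
\[
 a'\equiv a_0\pmod m,\qquad a'\equiv\pm y\equiv\pm\ell_\mp/(2a)\pmod{\ell_\pm}.
\]
It therefore suffices that, for both signs, the class $a'+a'^{-1}$ modulo $\ell_\pm$ is not deficient for $\mathcal T'$. Such a class contains at least $\delta'X/(4C)\geq2$ elements of $\mathcal T'$.

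The sign, the prime $\ell_\pm$ and this class leave at most two possibilities for $\ell_\mp$. By Lemma~\ref{sieve}, at most $64C/\delta'$ pairs $(\ell_+,\ell_-)$ fail. This is less than the number of pairs.
\end{proof}

\subsection{Dedekind sums}

Let $m\geq5$ and $r>m^3$ be primes. Let $\chi$ be an even character modulo $m$ with values in $\F_r$, with $\chi(0)=0$. We write $B_1,B_2$ for the Bernoulli polynomials and $\saw{x}=B_1(\{x\})$ for $x\notin\Z$. Define elements of $\F_r$ by
\[
 \beta=\sum_{j=1}^{m-1}\chi(j)B_2\left(\frac jm\right),\qquad
 s_\chi(a)=\sum_{j=1}^{m-1}\chi(j)\saw{\frac jm}\saw{\frac{aj}m}.
\]

\begin{lemma}\label{maillet}
There is an integer $1\leq a<m$ with $s_\chi(a)\neq0$.
\end{lemma}

\begin{proof}
Put $h=(m-1)/2$, and let $\mathbf M$ be the $h\times h$ matrix with entries $\saw{ab/m}$; this is a form of Maillet's matrix. It sends each odd complex character $\psi$ modulo $m$ to $\frac12B_{1,\psi}\overline\psi$, and $B_{1,\psi}\neq0$. Hence $\det\mathbf M\neq0$. By Hadamard's inequality, the integer matrix $2m\mathbf M$ has determinant of absolute value less than $m^{3h/2}<r^{h/2}$. So the rank of $\mathbf M$ modulo $r$ exceeds $h/2$. It follows that $\mathbf M\Delta\mathbf M\neq0$ over $\F_r$, where $\Delta$ is diagonal with entries $\chi(1),\dots,\chi(h)$. The $(a,b)$ entry of this product is $s_\chi(ab^{-1})/(2\chi(b))$.
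\end{proof}

Let $Q(x,y)=A_1x^2+A_2xy+A_3y^2$ have integer coefficients and be a product of two linear forms with positive real coefficients. Shintani \cite[\S1]{Shintani} proved that, for $x>0$ and $y\geq0$, the series
\begin{equation}\label{shintani}
 \sum_{i,j\geq0}Q(x+i,y+j)^{-s}
\end{equation}
continues meromorphically, and he evaluated it at the non-positive integers. Its value at $s=0$ is
\begin{equation}\label{shzero}
 B_1(x)B_1(y)+\frac{A_2}{4A_3}B_2(x)+\frac{A_2}{4A_1}B_2(y).
\end{equation}

Call $v=(v_1,v_2)\in\Z^2$ \emph{admissible} if it is primitive and $m\mid v_2$. Let $v,w$ be admissible with $c=\det(v,w)>0$, and suppose $r\nmid cA_1A_3$. Put $\mathcal C(v,w)=\{xv+yw:x>0,\ y\geq0\}$. For $1\leq j<m$, let $Z_j$ be the value at $s=0$ of $\sum Q(x,y)^{-s}$, summed over the integer points $z=xv+yw$ of $\mathcal C(v,w)$ with $z_2\equiv j\pmod m$. By (\ref{shzero}) this is an $r$-integral rational number. Define
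\[
 Z(v,w;Q)=\sum_j\chi(j)Z_j,\qquad D(v,w)=\sum_z\chi(z_2)B_1(x)B_1(y),
\]
where the second sum is over the integer points $z=xv+yw$ with $0<x,y<1$. Both lie in $\F_r$.

\begin{lemma}\label{cone}
We have
\[
 Z(v,w;Q)=D(v,w)+\frac{m\beta A_2}{4c}\left(\frac1{A_3\chi(w_1)}+\frac1{A_1\chi(v_1)}\right).
\]
Suppose in addition that $\beta=0$, that $v'$ is admissible and lies in the interior of $\mathcal C(v,w)$, and that $\det(v,v')+\det(v',w)<r$. Then $D(v,w)=D(v,v')+D(v',w)$.
\end{lemma}

\begin{proof}
Since $v$ and $w$ are primitive, an integer point with $x\in\Z$ or $y\in\Z$ has both in $\Z$, and so has $m\mid z_2$. Thus we must sum $\chi(z_2)$ times (\ref{shzero}) over the points with $0<x,y<1$. On these points $cy=\det(v,z)$ takes each of the values $1,\dots,c-1$ once, and $cy\equiv v_1z_2\pmod m$. Also $m\mid c$. The multiplication formula for $B_2$ gives
\[
 \sum_z\chi(z_2)B_2(y)=\frac1{\chi(v_1)}\sum_{j=1}^{c-1}\chi(j)B_2\left(\frac jc\right)=\frac{m\beta}{c\,\chi(v_1)}.
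\]
The sum of $B_2(x)$ is treated in the same way, using $cx\equiv-w_1z_2\pmod m$. This proves the formula.

The cone $\mathcal C(v,w)$ is the disjoint union of $\mathcal C(v,v')$ and $\mathcal C(v',w)$. On all three cones use the form $(\det(v,z)+\det(z,w))^2$, whose values at $v,v',w$ are prime to $r$. The three values of $Z$ are then additive, and they equal the values of $D$ when $\beta=0$.
\end{proof}

Write $Q_t=x^2+txy+y^2$.

\begin{prop}\label{dedekind}
Let $a$ be as in Lemma~\ref{maillet} and put $v^\pm=(a,\pm m)$. Let $w$ be admissible with $\chi(w_1)=\chi(a)$ and $c^\pm=\det(v^\pm,w)>0$, and suppose $c^++c^-+2am<r$. Then, for at least one of the signs, there is at most one integer $3\leq t<r$ with $Z(v^\pm,w;Q_t)=0$.
\end{prop}

\begin{proof}
Lemma~\ref{cone} gives
\[
 Z(v^\pm,w;Q_t)=D(v^\pm,w)+\frac{m\beta\,t}{2c^\pm\chi(a)},
\]
which settles the case $\beta\neq0$. Suppose $\beta=0$. Put $v^0=(1,0)$. Directly from the definition, $D(v^-,v^0)=D(v^0,v^+)=-s_\chi(a)$. Now $v^0$ is interior to $\mathcal C(v^-,v^+)$, and $v^+$ is interior to $\mathcal C(v^-,w)$. Using additivity twice,
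\[
 D(v^-,w)-D(v^+,w)=D(v^-,v^+)=-2s_\chi(a)\neq0.
\]
So one of $D(v^\pm,w)$ is non-zero.
\end{proof}

\subsection{Brumer--Stark units}\label{units}

Let $t\geq3$ and $F=\Q(\sqrt{t^2-4})$, with ring of integers $\OO$. Let $\mf f$ be a non-zero ideal of $\OO$. For $\sigma$ in the narrow ray class group $Cl^+_{\mf f}$, or in a quotient of it, let $\zeta(s,\sigma)$ be the sum of $N\mf a^{-s}$ over the integral ideals prime to $\mf f$ in the class $\sigma$. The value $\zeta(0,\sigma)$ is rational, and its denominator divides the number of roots of unity in the narrow ray class field \cite{DR}. If $\iota_1,\iota_2\in Cl^+_{\mf f}$ are the complex conjugations at the two real places, the functional equation gives
\begin{equation}\label{odd}
 \zeta(-k,\iota_j\sigma)=-\zeta(-k,\sigma)\qquad(k=0,2,4,\dots).
\end{equation}

Put $G=Cl^+_{\mf f}/\langle\iota_1\iota_2\rangle$. The trivial class of $G$ consists of the ideals that have a totally positive generator congruent to $\pm1$ modulo $\mf f$. Let $H/F$ be the class field with group $G$. It is either a CM field or totally real. Its degree and $\log|d_H|$ are at most $(tN\mf f)^{O(1)}$.

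Suppose $H$ is a CM field. Let $\mf b\nmid\mf f$ be a prime of $F$ of degree one and norm $b\geq5$ that lies in the trivial class. Then $1$ is the only root of unity in $H$ that is congruent to $1$ modulo $\mf b$. Put
\[
 \theta=(1-b)\sum_{\sigma\in G}\zeta(0,\sigma)\sigma^{-1},
\]
which lies in $\Z[G]$ by \cite{CN,DR}. The following is the Brumer--Stark conjecture. It was proved away from $2$ by Dasgupta and Kakde \cite{DK}, and in full by Dasgupta, Kakde, Silliman and Wang \cite[Theorem 1.1]{DKSW}.

\begin{prop}\label{BS}
For each ideal $\mf A$ of $H$ prime to $\mf b$, there is a unique generator $u(\mf A)$ of $\mf A^\theta$ that is congruent to $1$ modulo $\mf b$ and has absolute value $1$ at every archimedean place. The map $\mf A\mapsto u(\mf A)$ is a $G$-homomorphism, and $u((\alpha))=\alpha^\theta$ when $\alpha\equiv1\pmod{\mf b}$.
\end{prop}

\begin{proof}
The cited theorem gives existence for primes $\mf A$ that split completely over $F$ and are prime to $\mf f\mf b$. For $\alpha\equiv1\pmod{\mf b}$, the element $\alpha^\theta$ has the required properties, by (\ref{odd}). Every ray class of $H$ modulo $\mf b$ contains a prime of the first kind, so existence follows in general. The quotient of two such generators is a root of unity congruent to $1$ modulo $\mf b$. This gives uniqueness, and hence the remaining claims.
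\end{proof}

Next let $\ell\nmid6b\,d_FN\mf f$ be a prime that splits in $F$ as $\mf l\,\mf l'$, with $\mf l$ in the trivial class of $G$. We call $\mathcal D=(t,\mf f,\mf b,\mf l)$ a \emph{datum} of \emph{size} $\max(t,N\mf f,b,\ell)$. Let $\mf L$ be a prime of $H$ above $\mf l$, and let $\sigma'\in G$ be the class of $\mf l'$. Define
\begin{equation}\label{defU}
 U=u(\mf L)^{(\ell-1)(1-\sigma'^{-1})}.
\end{equation}
We also allow data for which $H$ is totally real, and then put $U=1$. Let
\[
 \Pi_{\mathcal D}\in\Z[1/\ell][X]
\]
be the monic minimal polynomial of $U$ over $\Q$. It does not depend on the choice of $\mf L$.

We recall how $U$ is determined by zeta values. Let $\zeta^{\mf g}(s)$ denote $\zeta(s,1)$, for the trivial class of $G$, with the ideals not prime to $\mf g$ omitted. By \cite{CN,DR} there is a $\Z_\ell$-valued measure $\mu$ on $\Z_\ell^*$ with
\begin{equation}\label{moments}
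 \int x^k\,d\mu(x)=(1-b^{k+1})\,\zeta^{(\ell)}(-k)\qquad(k\geq0).
\end{equation}
Embed $H$ in $H_{\mf L}=\Q_\ell$, and take the branch of the logarithm with $\log_\ell\ell=0$. The element $u'=u(\mf L)^{1-\sigma'^{-1}}$ is the Brumer--Stark unit for the zeta functions with the Euler factors at $\mf f\,\mf l'$ removed. Gross's conjecture \cite{Gross} in rank one, proved by Dasgupta, Darmon and Pollack \cite{DDP} and Ventullo \cite{Ventullo}, states that $\log_\ell u'=\int\log_\ell x\,d\mu(x)$. Therefore
\begin{equation}\label{gross}
 U=\ell^{(\ell-1)(1-b)\zeta^{\mf l'}(0)}
 \exp\left(\sum_{j\geq1}\frac{(-1)^{j-1}}j\int(x^{\ell-1}-1)^j\,d\mu(x)\right).
\end{equation}
When $H$ is totally real this also holds, since the zeta values involved vanish by (\ref{odd}).

Formulas of this kind have been used in practice to compute these units \cite{DK2,DJ}. We need a bound on the running time.

\begin{prop}\label{compute}
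One can list all data $\mathcal D$ of size at most $B$, together with the polynomials $\Pi_{\mathcal D}$, in deterministic time $B^{O(1)}$.
\end{prop}

\begin{proof}
Let $\epsilon_0>1$ generate the totally positive units of $F$. Its trace is at most $t$, so it can be found by search. An ideal with a totally positive generator has exactly one generator $\alpha=x+y\epsilon_0$ with $x>0$ and $y\geq0$. The ideal is in the trivial class precisely when $\alpha\in\pm\epsilon_0^{\Z}$ modulo $\mf f$. Since $N\alpha\geq x^2+y^2$, a search through $B^{O(1)}$ elements $\alpha$ finds all choices of $\mf b$ and $\mf l$.

Split these generators into classes modulo $\ell N\mf f\cdot\Z[\epsilon_0]$. This expresses each of $\zeta^{(\ell)}(s)$ and $\zeta^{\mf l'}(s)$ as $(\ell N\mf f)^{-2s}$ times a sum of $B^{O(1)}$ series of the form (\ref{shintani}). Shintani's formula writes the value of such a series at $-k$ as a combination of the products $B_i(x)B_{2k+2-i}(y)$, whose coefficients are Taylor coefficients of explicit rational functions. So the moments (\ref{moments}) can be computed exactly in time $(B(k+1))^{O(1)}$. The $j$-th integral in (\ref{gross}) is divisible by $\ell^j$. Hence we can compute $J$ digits of $U\in\Q_\ell$ in time $(BJ)^{O(1)}$.

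By the functional equation, the coefficients of $\theta$ are at most $B^{O(1)}$ in absolute value. Thus there are computable $V,d\leq B^{O(1)}$ such that $[H:\Q]\leq d$ and $y=\ell^VU$ is an algebraic integer. All conjugates of $y$ have absolute value $\ell^V$, so its minimal polynomial has Euclidean length at most $(2\ell^V)^d$.

Suppose $h\in\Z[X]$ has degree at most $d$ and length at most $(4\ell^V)^d$, and that $h(y)\equiv0\pmod{\mf L^J}$. The norm of $h(y)$ is divisible by $\ell^J$ and is at most $\exp(B^{O(1)})$ in absolute value. For a suitable $J\leq B^{O(1)}$ this forces $h(y)=0$. Apply lattice reduction \cite{LLL} to the lattice of polynomials that satisfy the congruence, in degrees $1,2,\dots$ successively. A non-zero $h$ of the stated length is first found at the degree of $y$, and it gives $\Pi_{\mathcal D}$.
\end{proof}

\section{Main theorem}\label{main}

\begin{theorem}\label{T:main}
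Assume Hypothesis~Z. There are constants $c_1<c_2$, depending only on $\vartheta$, with the following property. Let $q=p^n$ with $p>L^{c_2}$, and let $r>L^{c_2}$ be a prime factor of $q-1$. Then there are a datum $\mathcal D$ of size at most $L^{c_1}$ and a monic irreducible factor of $\Pi_{\mathcal D}$ over $\F_q$ whose constant term is not an $r$-th power in $\F_q$.
\end{theorem}

\begin{proof}
Finitely many small quantities occur in the proof, and their bounds do not depend on $c_2$ or $r$. We choose $c_2$ so that $p$ and $r$ exceed all of them.

\medskip\noindent\emph{Step 1: a non-zero cone sum.}
Take $m$ and $a_0$ from Proposition~\ref{traces}. The group $\F_m^*/(\F_m^*)^{2n}$ is cyclic of order $2n$, and $p$ has order $n$ in it. So $p=g^2$ for some generator $g$. Since $p^n=1$ in $\F_r$, we can define a character of this group by $\chi(g)=\pm p^{-1}\in\F_r^*$, with the sign chosen so that $\chi(g)\neq1$. As $4n\mid m-1$, we have
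\begin{equation}\label{chi}
 \chi\neq1,\qquad\chi(-1)=\chi(a_0)=1,\qquad\chi(p)=p^{-2}.
\end{equation}
Take $a$ from Lemma~\ref{maillet}, and then $w$ from Proposition~\ref{traces}. By Proposition~\ref{dedekind}, there are $v\in\{v^+,v^-\}$ and $\gamma\in SL_2(\Z)$, with small good trace $t$, such that
\begin{equation}\label{nonzero}
 \gamma v=w,\qquad Z(v,w;Q_t)\neq0.
\end{equation}
Modulo $m$, the matrix $\gamma$ is upper triangular with diagonal entries $a_0,a_0^{-1}$.

\medskip\noindent\emph{Step 2: a non-zero $L$-value.}
Let $\epsilon>1$ be a root of $X^2-tX+1$ and let $F=\Q(\epsilon)$. Since $t$ is good, $p$ is inert in $F$. Since $t^2-4\equiv(a_0-a_0^{-1})^2\not\equiv0\pmod m$, the index $f=[\OO:\Z[\epsilon]]<t$ is prime to $m$. Moreover $m$ splits as $\mf m\mf m'$, where $\epsilon\equiv a_0^{-1}\pmod{\mf m}$.

Identify $\Q^2$ with $F$ by $xv+yw\mapsto x+y\epsilon$. Then $\gamma$ becomes multiplication by $\epsilon$, and $Q_t$ becomes the norm. The cone $\mathcal C(v,w)$ becomes a fundamental domain for the action of $\epsilon^\Z$ on the totally positive elements. The lattice $\Z^2$ becomes a $\Z[\epsilon]$-module $\Lambda$. Put $\mf a=\OO\Lambda$, so that $f\mf a\subset\Lambda\subset\mf a$.

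Define $\phi:\mf a\to\F_r$ by $\phi(z)=\chi(z_2)$ on $\Lambda$ and $\phi=0$ elsewhere. We have $(\xi z)_2\equiv\xi z_2\pmod{\mf m}$ for $\xi\in\Z[\epsilon]$ and $z\in\Lambda$. It follows that $\phi$ is periodic modulo $f\mf m\mf a=f\mf m\Lambda$, and that
\[
 \phi(\epsilon z)=\phi(z),\qquad\phi(kz)=\chi(k)\phi(z)\quad\text{for integers $k$ prime to $fm$}.
\]
For an integral ideal $\mf c$, let $\Phi(\mf c)$ be the sum of $\phi(\alpha)$ over the totally positive generators $\alpha$ of $\mf a\mf c$, taken modulo $\epsilon^\Z$.

Write $\mf c=\mf d\mf e$, where $\mf d=\mf c+f\mf m$. For a fixed divisor $\mf d$ of $f\mf m$, the ideal $\mf e$ runs over the integral ideals prime to $\mf f=f\mf m\mf d^{-1}$. The value $\Phi(\mf d\mf e)$ depends only on the class of $\mf e$ in $Cl^+_{\mf f}$. Indeed, suppose $\mf e'=\xi\mf e$ with $\xi$ totally positive and congruent to $1$ modulo $\mf f$. Then $\alpha\mapsto\xi\alpha$ matches up the generators, and $\xi\alpha-\alpha\in\mf a\mf d\mf f=f\mf m\mf a$. We thus obtain a function $\Phi_{\mf d}$ on $Cl^+_{\mf f}$, which satisfies
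\begin{equation}\label{central}
 \Phi_{\mf d}((k)\sigma)=\chi(k)\Phi_{\mf d}(\sigma)\qquad(k>0,\ (k,fm)=1).
\end{equation}

Replace the values of $\chi$ temporarily by their least non-negative residues. This preserves the periodicity and the $\epsilon$-invariance of $\phi$, and we have the identity of Dirichlet series
\[
 \sum_{\alpha\in\mathcal C(v,w)\cap\mf a}\phi(\alpha)N\alpha^{-s}
 =\sum_{\mf d\mid f\mf m}N(\mf a\mf d)^{-s}\sum_{\sigma\in Cl^+_{\mf f}}\Phi_{\mf d}(\sigma)\zeta(s,\sigma).
\]
The ray class fields involved have small degree. So $r$ divides neither $|Cl^+_{\mf f}|$ nor the denominator of any $\zeta(0,\sigma)$. Put $s=0$ and reduce modulo $r$. By (\ref{nonzero}), the inner sum on the right is non-zero for some $\mf d$. Fix this $\mf d$ and the corresponding $\mf f$.

Expand $\Phi_{\mf d}$ in characters with values in $\overline{\F}_r$. Using (\ref{central}), we find a character $\eta$ of $Cl^+_{\mf f}$ such that
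\begin{equation}\label{eta}
 L(0,\eta):=\sum_\sigma\eta(\sigma)\zeta(0,\sigma)\neq0,\qquad\eta((k))=\chi(k)\quad(k>0,\ (k,fm)=1).
\end{equation}
By (\ref{odd}) we have $\eta(\iota_1)=\eta(\iota_2)=-1$. Hence $\eta$ is a character of the group $G$ of \S\ref{units}, and $H$ is a CM field. Note that $\mf m'\nmid\mf f$, so $H/\Q$ is unramified at the primes above $\mf m'$.

\medskip\noindent\emph{Step 3: a ray class character of $H$.}
By Lemma~\ref{pnt} and orthogonality, the trivial class of $G$ contains a degree-one prime $\mf b\nmid\mf f$ of small norm $b\geq5$. Let $\theta$ and $u$ be as in Proposition~\ref{BS}.

Let $\mf P$ be a prime of $H$ above $p$. Let $\varphi\in G$ be the class of the prime $p\OO$, and let $e$ be its order. The residue field $k_{\mf P}$ has $p^{2e}$ elements, and $\varphi$ acts on it by $x\mapsto x^{p^2}$. By (\ref{chi}) and (\ref{eta}),
\[
 \eta(\varphi)=p^{-2}.
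\]
In particular $r\mid p^{2e}-1$, so there is a surjective homomorphism $\kappa$ from $k_{\mf P}^*$ to the additive group $\F_r$. For $\alpha\in H^*$ prime to $p$, put
\[
 \kappa_\eta(\alpha)=\sum_{\sigma\in G}\eta(\sigma)\,\kappa(\sigma\alpha\bmod\mf P)\in\overline{\F}_r .
\]
This is a homomorphism, and $\kappa_\eta(\tau^{-1}\alpha)=\eta(\tau)\kappa_\eta(\alpha)$ for $\tau\in G$. Therefore
\begin{equation}\label{eigen}
 \kappa_\eta(\alpha^\theta)=(1-b)L(0,\eta)\,\kappa_\eta(\alpha).
\end{equation}

Define $\Theta(\mf A)=\kappa_\eta(u(\mf A))$ for ideals $\mf A$ prime to $p\mf b$. By Proposition~\ref{BS}, $\Theta$ is a homomorphism on the ray class group of $H$ modulo $p\mf b$. We claim that it is non-zero. Choose $\alpha$ congruent to $1$ modulo $\mf b$ and modulo every prime above $p$ other than $\mf P$, with $\kappa(\alpha\bmod\mf P)=1$. Only the powers of $\varphi$ contribute to $\kappa_\eta(\alpha)$, so
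\[
 \kappa_\eta(\alpha)=\sum_{j=0}^{e-1}\eta(\varphi)^jp^{2j}=e\neq0.
\]
Now (\ref{eta}) and (\ref{eigen}) give $\Theta((\alpha))\neq0$, as claimed. Composing $\Theta$ with a suitable additive character, we obtain a complex ray class character $\psi_1$ of $H$ modulo $p\mf b$, of order $r$, that is trivial on the kernel of $\Theta$.

\medskip\noindent\emph{Step 4: the choice of $\mf l$.}
Let $\chi_0$ be a complex character modulo $m$ with the same kernel as $\chi$, and put $\psi_2=\chi_0\circ N_{H/\Q}$. The field cut out by $\chi_0$ is ramified at $m$. By the last remark of Step~2, it is not contained in $H$. So $\psi_2$ is non-principal. Its order divides $2n$ and is prime to $r$, so $\psi_1\psi_2$ is non-principal too.

Apply Lemma~\ref{pnt} with $K=H$ and $\mf c=pm\mf b$. The quantity $\mathcal L$ is small, whatever the size of $r$, and
\[
 \sum_{\mf L}(1-\psi_1(\mf L))(1-\psi_2(\mf L))\,W(N\mf L/x)\log N\mf L=x+O(x^\vartheta\mathcal L).
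\]
Hence there is a degree-one prime $\mf L$ of $H$, of small norm $\ell>6bfm\,d_F$, with
\[
 \Theta(\mf L)\neq0,\qquad\chi(\ell)\neq1.
\]
Let $\mf l$ be the prime of $F$ below $\mf L$. Then $\mathcal D=(t,\mf f,\mf b,\mf l)$ is a datum of small size. Since $\mf l$ is in the trivial class, $\eta(\sigma')=\eta((\ell))=\chi(\ell)$. By (\ref{defU}),
\[
 \kappa_\eta(U)=(\ell-1)(1-\chi(\ell))\,\Theta(\mf L)\neq0.
\]

It follows that some conjugate of $U$ reduces to an element $y\in k_{\mf P}^*$ that is not an $r$-th power. Since $r\nmid n$, it is not an $r$-th power in the extension $\F_{q^{2e}}$ of degree $n$, nor therefore in $\F_q(y)$. The norm $\F_q(y)^*\to\F_q^*$ is a surjection of cyclic groups of order divisible by $r$, so the norm of $y$ is not an $r$-th power. Up to sign, this norm is the constant term of the minimal polynomial of $y$ over $\F_q$, which divides $\Pi_{\mathcal D}$. As $r$ is odd, the proof is complete.
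\end{proof}

\section{Consequences of Theorem \ref{T:main}}\label{cons}

It remains to factor the polynomials $\Pi_{\mathcal D}$ and to deal with the small prime factors of $q-1$. Under GRH both tasks are covered by the methods of Huang \cite{Huang}, R\'onyai \cite{Ronyai} and Evdokimov \cite{Evdokimov}. We give their argument to confirm that Hypothesis~Z suffices. One could appeal instead to the general factoring algorithm of \cite{Factor}.

\begin{lemma}\label{split}
Let $K/\Q$ be a Galois extension of degree $d<p$, given by a defining polynomial, in which $p$ is unramified. Given $\F_q$, one can decompose $\OO_K\otimes\F_q$ into fields in deterministic polynomial time.
\end{lemma}

\begin{proof}
The algebra $\OO_K/p$ and the action of the Galois group can be computed in polynomial time \cite[\S\S3--4]{Lenstra}. Linear algebra then gives $A=\{x\in\OO_K\otimes\F_q:x^p=x\}$. This is a product of copies of $\F_p$, permuted transitively by the Galois group, and it contains all the idempotents. It suffices to find one primitive idempotent.

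Suppose first that, for each prime $\nu\leq d$, we have the field $k_\nu=\F_p(\zeta_\nu)$ and an element of it that is not a $\nu$-th power. Then we can extract $\nu$-th roots in $k_\nu$ \cite{AMM}. Let $e\in A$ be a non-zero idempotent, initially $1$. Replacing $e$ repeatedly by a non-zero product with a conjugate, we may assume that its distinct conjugates are orthogonal. Its stabilizer then permutes the factors of $eA$ transitively.

If $e$ is not primitive, some $\sigma$ in the stabilizer acts on $eA$ with prime order $\nu$. Find $y\neq0$ in $eA\otimes k_\nu$ with $\sigma y=\zeta_\nu y$. If $y$ is a unit, raise it to the prime-to-$\nu$ part of $|k_\nu^*|$, and then repeatedly to the power $\nu$. The last non-scalar element $y'$ so obtained has $y'^\nu$ scalar, so $y'-\rho$ is a non-zero zero divisor for some $\nu$-th root $\rho\in k_\nu$ of this scalar. In either case we have a non-zero zero divisor. Its $|k_\nu^*|$-th power is a smaller non-zero idempotent of $eA$. After at most $d$ rounds, $e$ is primitive.

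We construct the auxiliary data for $\nu=2,3,5,\dots$ in turn. The field $k_\nu$ comes from the procedure above for $K=\Q(\zeta_\nu)$ over $\F_p$, which uses only smaller primes. By Lemma~\ref{kummer} there is a prime $m\leq(\nu\log p)^{O(1)}$, with $m\equiv1\pmod\nu$, modulo which $p$ is not a $\nu$-th power. Let $\psi$ be a character modulo $m$ of order $\nu$ with values in $k_\nu$, and form the Gauss sum $\tau\in\Z[\zeta_m]\otimes k_\nu$. Then $\tau^\nu\in k_\nu^*$ and $\tau^{|k_\nu|-1}=\psi(|k_\nu|)^{-1}$. This is not $1$, since $[k_\nu:\F_p]<\nu$. So $\tau^\nu$ is not a $\nu$-th power in $k_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:gen}]
Let $c_3>c_2$ be a sufficiently large constant. If $p\leq L^{c_3}$, use the algorithm of \cite{Shoup,Shp90}, which lists a set containing a primitive root in time $(np)^{O(1)}$. Suppose then that $p>L^{c_3}$. It suffices to output a set that contains, for every prime $r\mid q-1$, an element that is not an $r$-th power.

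Use Proposition~\ref{compute} to list the polynomials $\Pi_{\mathcal D}$ for all data of size at most $L^{c_1}$. The splitting field $K$ of $\Pi_{\mathcal D}$ lies in the compositum of $H$ and its conjugate. So it has small degree and is unramified at $p$, and it can be computed in time $L^{O(1)}$ \cite[\S3]{Lenstra}. By Lemma~\ref{split} we can compute the images of $U$ in the factors of $\OO_K\otimes\F_q$. Their minimal polynomials are the irreducible factors of $\Pi_{\mathcal D}$ over $\F_q$. Output all the constant terms, which are non-zero because $U$ is an $\ell$-unit. By Theorem~\ref{T:main}, this takes care of every $r>L^{c_2}$.

The prime factors $r\leq L^{c_2}$ are found by trial division. For each, Lemma~\ref{kummer} lets us find a small prime $m$ modulo which the order of $p$ is divisible by $nr$. Apply Lemma~\ref{split} to $\Q(\zeta_m)$ and $\Q(\zeta_r)$. We obtain an extension of $\F_q$ of degree divisible by $r$, and an element $\zeta_r\in\F_q^*$ of order $r$. Solve the linear equation $y^q=\zeta_ry$ with $y\neq0$ in that extension, and output $y^r$. This element lies in $\F_q$, and it is not an $r$-th power because $(y^r)^{(q-1)/r}=\zeta_r$.
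\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:search}]
Let $g_1,\dots,g_k$ be the generators given by Theorem~\ref{T:gen}, and put $J=EkL$. By trial division write $q-1=AA'$, where the prime factors of $A$ are at most $J$ and those of $A'$ exceed $J$. For each prime $r\mid A$, pick a $g_i$ that is not an $r$-th power and raise it to the prime-to-$r$ part of $q-1$. The product $z$ of these elements has order $A$. Output
\[
 y_j=z\prod_{i=1}^kg_i^{Aj^{i-1}}\qquad(1\leq j\leq J).
\]
No $y_j$ is an $r$-th power for a prime $r\mid A$.

Now let $r$ be a prime factor of $A'$. Let $\lambda_1,\dots,\lambda_k$ be the discrete logarithms of the $g_i$, reduced modulo $r$; they are not all zero. Then $y_j$ is an $r$-th power exactly when $\sum_i\lambda_ij^{i-1}\equiv0\pmod r$. Since $r>J$, this happens for at most $k-1$ values of $j$. There are at most $L$ such primes $r$, so fewer than $kL=J/E$ of the $y_j$ fail to be primitive roots.
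\end{proof}

\begin{proof}[Proof of Corollaries~\ref{C:factor}, \ref{C:nonres} and \ref{C:advice}]
Compute the list of Theorem~\ref{T:search} with $E=2$. For Corollary~\ref{C:factor}, find an entry $y$ with $y^{(q-1)/r}\neq1$ for every prime $r\mid q-1$, and compute its minimal polynomial over $\F_p$. For Corollary~\ref{C:nonres}, find an entry with $y^{(q-1)/k}\neq1$. For Corollary~\ref{C:advice}, the advice is the position of a primitive root in the list.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AMM} L.~Adleman, K.~Manders and G.~Miller, On taking roots in finite fields, \emph{Proc. 18th FOCS} (1977), 175--178.

\bibitem{Bach} E.~Bach, Comments on search procedures for primitive roots, \emph{Math. Comp.} 66 (1997), 1719--1727.

\bibitem{Bagger} G.~K.~Bagger, A note on least primitive roots, arXiv:2608.20431.

\bibitem{Biro} A.~Bir\'o, Yokoi's conjecture, \emph{Acta Arith.} 106 (2003), 85--104.

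\bibitem{BS} J.~Buchmann and V.~Shoup, Constructing nonresidues in finite fields and the extended Riemann hypothesis, \emph{Math. Comp.} 65 (1996), 1311--1326.

\bibitem{Burgess} D.~A.~Burgess, On character sums and primitive roots, \emph{Proc. London Math. Soc.} (3) 12 (1962), 179--192.

\bibitem{CN} P.~Cassou-Nogu\`es, Valeurs aux entiers n\'egatifs des fonctions z\^eta et fonctions z\^eta $p$-adiques, \emph{Invent. Math.} 51 (1979), 29--59.

\bibitem{CT} Cureton and Thorner, A quasi-Riemann hypothesis for Dedekind zeta functions, preprint, hexagon:2610.00200v2 (2026).

\bibitem{DJ} H.~Damm-Johnsen, Modular algorithms for Gross--Stark units and Stark--Heegner points, arXiv:2301.08977.

\bibitem{DDP} S.~Dasgupta, H.~Darmon and R.~Pollack, Hilbert modular forms and the Gross--Stark conjecture, \emph{Ann. of Math.} 174 (2011), 439--484.

\bibitem{DK} S.~Dasgupta and M.~Kakde, On the Brumer--Stark conjecture, \emph{Ann. of Math.} 197 (2023), 289--388.

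\bibitem{DK2} S.~Dasgupta and M.~Kakde, Brumer--Stark units and explicit class field theory, \emph{Duke Math. J.} 173 (2024); arXiv:2103.02516.

\bibitem{DKSW} S.~Dasgupta, M.~Kakde, J.~Silliman and J.~Wang, The Brumer--Stark conjecture over $\Z$, arXiv:2310.16399.

\bibitem{DR} P.~Deligne and K.~Ribet, Values of abelian $L$-functions at negative integers over totally real fields, \emph{Invent. Math.} 59 (1980), 227--286.

\bibitem{Evdokimov} S.~A.~Evdokimov, Factorization of solvable polynomials over finite fields and the generalized Riemann hypothesis, \emph{J. Soviet Math.} 59 (1992), 842--849.

\bibitem{Gross} B.~H.~Gross, $p$-adic $L$-series at $s=0$, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA} 28 (1981), 979--994.

\bibitem{Hayes} D.~R.~Hayes, Aligning Brumer--Stark elements into a Hecke character, working paper (1998).

\bibitem{Huang} M.-D.~Huang, Generalized Riemann hypothesis and factoring polynomials over finite fields, \emph{J. Algorithms} 12 (1991), 464--481.

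\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem{KKS} S.~Kopparty, M.~Kumar and M.~Saks, Efficient indexing of necklaces and irreducible polynomials over finite fields, \emph{Theory Comput.} 12 (2016), no.~7.

\bibitem{LLL} A.~K.~Lenstra, H.~W.~Lenstra, Jr. and L.~Lov\'asz, Factoring polynomials with rational coefficients, \emph{Math. Ann.} 261 (1982), 515--534.

\bibitem{Lenstra} H.~W.~Lenstra, Jr., Algorithms in algebraic number theory, \emph{Bull. Amer. Math. Soc.} 26 (1992), 211--244.

\bibitem{Liu} B.~Liu, Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis, arXiv:2610.26835.

\bibitem{MR} K.~Matom\"aki and M.~Radziwi\l\l, Multiplicative functions in short intervals, \emph{Ann. of Math.} 183 (2016), 1015--1056.

\bibitem{MT} K.~J.~McGown and T.~Trudgian, Explicit upper bounds on the least primitive root, \emph{Proc. Amer. Math. Soc.} 148 (2020), 1049--1061.

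\bibitem{QRH} OpenAI, The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$, preprint, 30 September 2026.

\bibitem{Factor} OpenAI, Deterministic polynomial factorization over prime fields, preprint, 4 October 2026.

\bibitem{Ronyai} L.~R\'onyai, Galois groups and factoring polynomials over finite fields, \emph{SIAM J. Discrete Math.} 5 (1992), 345--365.

\bibitem{Shintani} T.~Shintani, On evaluation of zeta functions of totally real algebraic number fields at non-positive integers, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA} 23 (1976), 393--417.

\bibitem{Shoup} V.~Shoup, Searching for primitive roots in finite fields, \emph{Math. Comp.} 58 (1992), 369--380.

\bibitem{Shp90} I.~E.~Shparlinski, On primitive elements in finite fields and on elliptic curves, \emph{Mat. Sb.} 181 (1990), 1196--1206.

\bibitem{Shp18} I.~E.~Shparlinski, On constructing primitive roots in finite fields with advice, \emph{IEEE Trans. Inform. Theory} 64 (2018), 7132--7136.

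\bibitem{Stevens} G.~Stevens, The cuspidal group and special values of $L$-functions, \emph{Trans. Amer. Math. Soc.} 291 (1985), 519--550.

\bibitem{Ventullo} K.~Ventullo, On the rank one abelian Gross--Stark conjecture, \emph{Comment. Math. Helv.} 90 (2015), 939--963.

\bibitem{Wang} Y.~Wang, On the least primitive root of a prime, \emph{Sci. Sinica} 10 (1961), 1--14.

\bibitem{Weil} A.~Weil, Jacobi sums as ``Gr\"ossencharaktere'', \emph{Trans. Amer. Math. Soc.} 73 (1952), 487--495.

\end{thebibliography}

\end{document}
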